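\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thmA}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
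\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Solvable groups of real-analytic diffeomorphisms of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the following problem: is the derived length of a solvable group of real-analytic diffeomorphisms of a closed manifold bounded, after passing to a subgroup of finite index, in terms of the dimension? The answer was known to be positive on the circle and for groups with a finite orbit. We solve the problem in dimension two: the optimal bound is $4$, on every closed surface. We also prove that such a group preserves a finite set or a finite union of analytic circles, unless the Euler characteristic vanishes and the elements homotopic to the identity form a metabelian group.
\end{abstract}

\section{Introduction}

By a classical theorem of Zassenhaus, the derived length of a solvable group of matrices is bounded in terms of the size of the matrices. Nothing of the kind holds for smooth diffeomorphisms of a surface. If a group $H$ is supported in a disc which wanders under a diffeomorphism $g$, then $H$ and $g$ generate the wreath product $H\wr\Z$, and iterating gives solvable groups of every derived length.

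This construction is not available for real-analytic diffeomorphisms. In 1993 Ghys proved that \emph{solvable groups of orientation-preserving analytic diffeomorphisms of the circle, and nilpotent groups of analytic diffeomorphisms of the sphere, are metabelian} \cite{Ghys}. On the sphere, he first finds a finite orbit and then studies the germs of the group at one of its points.

The local half of this method is now well understood. Martelo and Rib\'on bounded the derived length of solvable groups of germs in every dimension \cite{MR}, and Rib\'on found the optimal bound in dimensions $2$ to $5$ \cite{Ribon}. In \cite{Ribon} these results are presented as part of a program to describe the solvable groups of analytic diffeomorphisms of manifolds, and the existence of finite orbits for such groups and their derived subgroups is singled out as the next question.

Write $\ell(G)$ for the derived length of a group $G$. The \emph{virtual derived length} $\ell_v(G)$ is the least derived length of a subgroup of finite index. Every finite group acts faithfully and analytically on some closed surface, so a global bound depending only on the dimension must concern $\ell_v$. We therefore state the global problem as follows.

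\paragraph{Problem --} \emph{Let $G$ be a solvable group of analytic diffeomorphisms of a closed connected manifold $M$. Is $\ell_v(G)$ bounded in terms of $\dim M$, and what is the best bound?}

\medskip

On surfaces, earlier results need an extra hypothesis. Nilpotent groups have a finite orbit when the Euler characteristic is not zero (see \cite{Ghys,RibonNil}), and Firmo and Rib\'on obtained finite orbits and fixed points for certain nilpotent groups of the torus \cite{FR1,FR2}. Franks and Handel proved that solvable groups of \emph{area-preserving} analytic diffeomorphisms of the sphere are virtually abelian \cite{FH}. A general solvable group, however, has no finite orbit, even on the sphere \cite{HW}. On the torus it may happen that no non-trivial element has a periodic point.

\paragraph{Main results --} In what follows $S$ is a closed connected real-analytic surface and $\Diff^\omega(S)$ is its group of analytic diffeomorphisms. No group is assumed to be finitely generated. Our first theorem solves the Problem in dimension two.

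\begin{thmA}\label{t.length}
Every solvable subgroup $G$ of $\Diff^\omega(S)$ satisfies $\ell_v(G)\leq 4$. For every $S$ there is a solvable subgroup with $\ell_v(G)=4$.
\end{thmA}

It rests on the following substitute for the existence of a finite orbit.

\begin{thmA}\label{t.structure}
Let $G$ be a solvable subgroup of $\Diff^\omega(S)$. At least one of the following holds.
\begin{enumerate}
\item $G$ has a finite orbit.
\item $G$ preserves a non-empty finite union of disjoint embedded analytic circles.
\item $S$ is the torus or the Klein bottle, and the elements of $G$ homotopic to the identity form a metabelian group.
\end{enumerate}
\end{thmA}

\begin{rem}
None of the three cases can be omitted. The groups built in \S\ref{ss.examples} have a finite orbit, and a north-south map of the sphere whose derivatives at the poles have non-real eigenvalues preserves no analytic curve. The Euclidean motions of the plane act on the sphere of rays of $\R^3$, preserving a great circle and no finite set \cite{HW}. The maps $(x,y)\mapsto(x+t,y+u(x))$ form a transitive group of the torus which is metabelian and not abelian.
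\end{rem}

The hardest surface for Theorem~\ref{t.structure} is the torus, where the fixed point index gives no information. Our argument there is topological, and it also proves the following statement.

\begin{thmA}\label{t.free}
A solvable group of homeomorphisms of the torus which are homotopic to the identity is metabelian if it acts freely.
\end{thmA}

Theorem~\ref{t.length} has a consequence in dimension three.

\begin{cor}\label{c.three}
Let $M$ be a compact connected analytic $3$-manifold with non-empty boundary. Every solvable group $G$ of analytic diffeomorphisms of $M$ satisfies $\ell_v(G)\leq 10$.
\end{cor}

\paragraph{Overview of the article --} Section~\ref{s.prelim} collects the facts on analytic sets that we need, computes the index of a curve of fixed points, and explains the strategy. Theorem~\ref{t.structure} is proved in Section~\ref{s.euler} when $\chi(S)\neq0$, and in Section~\ref{s.torus}, together with Theorem~\ref{t.free}, when $\chi(S)=0$. Section~\ref{s.circle} treats groups which preserve a circle. In Section~\ref{s.proof} we prove Theorem~\ref{t.length} and Corollary~\ref{c.three}. Section~\ref{s.conclusion} lists what remains open.

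\section{Analytic sets and fixed points}\label{s.prelim}

We write $G'$, $G''$, \dots\ for the successive derived subgroups of $G$.

\subsection{Reducible groups}\label{ss.reducible}

\paragraph{Analytic sets --} A closed set $X\subset S$ is \emph{analytic} if it is locally the zero set of an analytic function. Finite unions of analytic sets are analytic, and so are their images and preimages under finite analytic coverings. If $X\neq S$, the set $\Sing(X)$ of points of $X$ near which $X$ is not a one-dimensional analytic submanifold is finite. When $\Sing(X)$ is empty, $X$ is a finite union of disjoint analytic circles.

\begin{dfn}
A subgroup of $\Diff^\omega(S)$ is \emph{reducible} if it preserves an analytic set other than $\emptyset$ and $S$. Otherwise it is \emph{irreducible}.
\end{dfn}

A group which preserves $X$ preserves $\Sing(X)$. So a group is reducible exactly when Item 1 or Item 2 of Theorem~\ref{t.structure} holds. If a subgroup of finite index of $G$ is reducible, so is $G$.

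\begin{lem}\label{l.normal}
Let $A$ be a normal subgroup of an irreducible group $G$. If $A$ is finite, it acts freely. If $A$ is infinite, it has no finite orbit.
\end{lem}

\begin{proof}
If $A$ is finite, the union of the sets $\Fix(a)$, for $a\in A\setminus\{\id\}$, is a proper $G$-invariant analytic set. Hence it is empty.

Suppose $A$ is infinite, and embed $S$ analytically in a Euclidean space \cite{Grauert}. The set $X_k$ of points whose $A$-orbit has at most $k$ elements is $G$-invariant. It is the common zero set of the functions
$$z\mapsto\prod_{0\leq i<j\leq k}\|a_i(z)-a_j(z)\|^2,\qquad a_0,\dots,a_k\in A.$$
The ring of analytic functions on $S$ is Noetherian \cite{Frisch}, so $X_k$ is analytic. When the $a_i$ are distinct the function above is not identically zero, so $X_k\neq S$. Hence $X_k=\emptyset$.
\end{proof}

\paragraph{Orientability --} If $S$ is not orientable, a group $G$ acts faithfully on the orientation cover by orientation-preserving lifts. The lifted group is reducible if and only if $G$ is, and an element homotopic to the identity lifts to one homotopic to the identity. If $S$ is orientable, the orientation-preserving elements form a subgroup of index at most $2$ which contains those homotopic to the identity. To prove Theorem~\ref{t.structure} and the upper bound of Theorem~\ref{t.length}, we may therefore make the following assumption.

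\begin{center}
\emph{Until the end of Section~\ref{s.circle}, $S$ is oriented and all groups preserve the orientation.}
\end{center}

\subsection{Groups with a finite orbit}

\begin{thm}[Martelo--Rib\'on \cite{MR}]\label{t.MR}
Let $G$ be a solvable group of formal diffeomorphisms of $(\C^n,0)$.
\begin{enumerate}
\item If the Zariski closure of the group of linear parts of $G$ is connected, then $\ell(G)\leq 2n$.
\item If all the linear parts are unipotent, then $\ell(G)\leq 2n-1$.
\end{enumerate}
\end{thm}

An analytic diffeomorphism of a connected manifold is determined by its Taylor series at a fixed point, and an algebraic group has finitely many components. Item 1 thus gives the following.

\begin{cor}\label{c.finite}
If a solvable subgroup $G$ of $\Diff^\omega(S)$ has a finite orbit, then $\ell_v(G)\leq4$.
\end{cor}

\subsection{Curves of fixed points}

A finite set canonically attached to a diffeomorphism is preserved by its centralizer. This is how finite orbits are found in \cite{Ghys}; see also \cite{FS}, and \cite{Bonatti} for the corresponding index argument with commuting vector fields. We use the idea in the following form.

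\begin{lem}[Index lemma]\label{l.index}
Let $A\subset\Diff^\omega(S)$ be an abelian group without finite orbit, and let $f\in A\setminus\{\id\}$.
\begin{enumerate}
\item $\Fix(f)$ is a finite, possibly empty, union of disjoint analytic circles. Two circles obtained in this way from two elements of $A$ are equal or disjoint.
\item Each of these circles has fixed point index $0$. In particular the Lefschetz number $\Lambda(f)$ vanishes.
\item If $S$ is the torus, none of these circles bounds a disc.
\end{enumerate}
\end{lem}

\begin{proof}
For $f,f_1\in A\setminus\{\id\}$, the set $\Fix(f)\cup\Fix(f_1)$ is a proper $A$-invariant analytic set. Its singular set is finite and $A$-invariant, hence empty. This proves Item 1.

Let $C$ be a component of $\Fix(f)$. Take analytic coordinates $(x,y)\in\R/\Z\times(-1,1)$ in which $C=\{y=0\}$. Near $C$ we have
$$f(x,y)=(x,y)+y^m\,v(x,y),$$
with $m\geq1$, $v$ analytic and $v(\cdot,0)\not\equiv0$. For every smooth function $\varphi$,
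$$\varphi\circ f(x,y)-\varphi(x,y)=y^m\,d\varphi_{(x,0)}\big(v(x,0)\big)+O(y^{m+1}).$$
Hence the vector field $v(\cdot,0)$ along $C$ is independent of the coordinates, up to multiplication by a nowhere vanishing function.

Let $E_C$ be the set of zeros of $v(\cdot,0)$ if this field is everywhere tangent to $C$, and the set of points where it belongs to $TC$ otherwise. By analyticity $E_C$ is finite. The union of the sets $E_C$ is $A$-invariant, hence empty. So $v(\cdot,0)$ does not vanish, and it is either everywhere tangent or everywhere transverse to $C$.

It follows that on the circles $\{y=\pm\delta\}$, for small $\delta>0$, the displacement $y^mv$ is either never vertical or never horizontal. It has degree $0$ on both circles, so the index of $C$ is $0$. Item 2 follows from the Lefschetz formula.

Suppose that $S$ is the torus and that some component $C$ bounds a disc $D$. Choose $C$ innermost, so that $f$ has no fixed point in the interior of $D$. Lift $D$ to the plane and let $F$ be the lift of $f$ fixing $\partial D$. Along a curve parallel and close to $\partial D$ inside $D$, the vector $F(z)-z$ is non-zero, and is either never normal or never tangent to the curve. So it has degree $1$, and $F$ has a fixed point in the interior of $D$. This contradiction proves Item 3.
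\end{proof}

\subsection{Strategies of proof of the main results}

\paragraph{Strategy of the proof of Theorem~\ref{t.structure} --} Suppose that $G$ is irreducible, and consider an abelian normal subgroup $A$ at the bottom of its derived series. By Lemmas~\ref{l.normal} and~\ref{l.index}, the fixed sets of the elements of $A$ consist of circles of index zero. This is impossible when $\chi(S)\neq0$.

On the torus we replace the index by an invariant measure. We show that a non-trivial $f\in A$ makes almost every point turn in a fixed direction, with non-zero speed, and that points turning in opposite senses are separated by curves which we call \emph{barriers}. The Key Lemma~\ref{l.key} uses the commutativity of $A$ to show that commutators cannot move mass across a barrier. So they preserve the sense of rotation of $f$. If $f$ lies in the second derived subgroup, its mean speed on the set of points turning in the positive sense must then vanish, and we get a contradiction.

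\paragraph{Strategy of the proof of Theorem~\ref{t.length} --} By Theorem~\ref{t.structure} and Corollary~\ref{c.finite}, the main remaining case is that of an invariant circle without finite orbit. Applying Theorem~\ref{t.MR} to the subgroup which fixes the circle pointwise would give the bound $5$. To obtain $4$ we work with formal vector fields along the whole circle, where a derivative cannot have constant sign.

\section{The case of non-zero Euler characteristic}\label{s.euler}

The existence of finite orbits for abelian groups, which is the heart of the next proof, is a special case of \cite{RibonNil}. In the analytic setting it follows at once from Lemma~\ref{l.index}.

\begin{prop}\label{p.euler}
If $\chi(S)\neq0$, every solvable subgroup $G$ of $\Diff^\omega(S)$ is reducible.
\end{prop}

\begin{proof}
Suppose $G$ is irreducible. Then it is infinite. Let $A$ be the last infinite term of its derived series. The finite group $A'$ acts freely by Lemma~\ref{l.normal}. The group $G/A'$ acts faithfully and irreducibly on the surface $S/A'$, whose Euler characteristic is not zero. So we may assume that $A$ is abelian. By Lemmas~\ref{l.normal} and~\ref{l.index}, $\Lambda(f)=0$ for every $f\in A\setminus\{\id\}$.

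Suppose some $f\in A$ has infinite order. We have $\Lambda(f^k)=\sum_j m_j\lambda_j^k$ for all $k\in\Z$, where the $m_j$ are integers and the $\lambda_j$ are distinct non-zero complex numbers. Since this vanishes for all $k\geq1$, all the $m_j$ vanish. Then $\chi(S)=\Lambda(f^0)=0$, a contradiction.

So $A$ is a torsion group. Torsion subgroups of $\GL(n,\Z)$ are finite, hence some $f\in A\setminus\{\id\}$ acts trivially on homology. Then $\Lambda(f)=\chi(S)\neq0$, again a contradiction.
\end{proof}

\section{The case of the torus}\label{s.torus}

\subsection{A topological statement}

Let $\T^2=\R^2/\Z^2$. A solvable group of homeomorphisms of $\T^2$ is amenable, so it preserves a Borel probability measure.

\begin{prop}\label{p.torus}
Let $H$ be a group of homeomorphisms of $\T^2$ which are homotopic to the identity and preserve a probability measure $\mu$. Let $A\subset H''$ be an abelian normal subgroup of $H$. Assume that
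\begin{enumerate}
\item[$(\ast)$] there is a family $\cC$ of pairwise disjoint essential simple closed curves, each of $\mu$-measure zero, such that for every $a\in A\setminus\{\id\}$ the set $\Fix(a)$ is a finite, possibly empty, union of curves of $\cC$.
\end{enumerate}
Then $A$ is trivial.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.free}]
Let $H$ be the group. If $H''$ were not trivial, the last non-trivial term $A$ of the derived series would satisfy $(\ast)$ with $\cC=\emptyset$, contradicting Proposition~\ref{p.torus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.structure}]
Let $G$ be solvable and irreducible. By Proposition~\ref{p.euler}, $S$ is the torus. Let $\mu$ be a $G$-invariant probability measure and let $H$ be the subgroup of elements homotopic to the identity. Suppose $H''$ is not trivial, and let $A$ be the last non-trivial term of the derived series of $H$. It is normal in $G$. It suffices to check $(\ast)$.

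If $A$ is finite, it acts freely by Lemma~\ref{l.normal}, and we take $\cC=\emptyset$. Otherwise $A$ has no finite orbit. Let $\cC$ be the family of all components of the sets $\Fix(a)$, for $a\in A\setminus\{\id\}$. By Lemma~\ref{l.index} these are pairwise disjoint essential analytic circles, and $G$ permutes them. A circle of positive measure would have finitely many images under $G$, and $G$ would be reducible. So $(\ast)$ holds.
\end{proof}

The rest of the section proves Proposition~\ref{p.torus}. We argue by contradiction and fix $f\in A\setminus\{\id\}$.

\subsection{Lifts and transverse foliations}

\paragraph{Preferred lifts --} Let $\widetilde H$ be the group of all lifts to $\R^2$ of elements of $H$. These lifts commute with $\Z^2$. If $\nu$ is a finite measure on $\T^2$, then
$$\rho_\nu(F)=\int_{\T^2}(F-\id)\,d\nu\in\R^2$$
is a homomorphism on the group of lifts of elements which preserve $\nu$. In particular $\rho_\mu$ vanishes on $\widetilde H'$. So $\widetilde H'$ contains no non-zero integer translation, and projects isomorphically onto $H'$. For $g\in H'$ we denote by $\tilde g$ its lift in $\widetilde H'$. Such lifts are also used, for nilpotent groups, in \cite{FR2}. Since $f\in H''$, we have
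\begin{equation}\label{e.zero}
\rho_\nu(\tilde f)=0\quad\text{for every finite $H'$-invariant measure $\nu$.}
\end{equation}

\begin{lem}\label{l.wandering}
Let $F$ be any lift of an element $a\in A\setminus\{\id\}$. Every component of $\R^2\setminus\Fix(F)$ is an $F$-invariant topological plane, all of whose points are wandering. The group $A$ is torsion-free.
\end{lem}

\begin{proof}
Over each curve of $\Fix(a)$, the map $F-\id$ is a constant integer vector. So $\Fix(F)$ is the preimage of finitely many curves of $\cC$, and a component of its complement is a strip or the whole plane. It is invariant, since $F$ preserves the orientation and fixes its boundary pointwise. By Brouwer's theory, every point is wandering for an orientation-preserving homeomorphism of the plane without fixed point (see \cite{Franks}). Finally, if $a^q=\id$ with $q\geq1$, then $\tilde a^q=\id$, and $\tilde a$ has no wandering point.
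\end{proof}

\paragraph{A transverse foliation --} A path is \emph{positively transverse} to an oriented topological foliation if it locally crosses the leaves from right to left. Every leaf of a foliation of the plane separates the plane, so such a foliation has no positively transverse loop.

\begin{thm}[Le Calvez \cite{LeCalvez}]\label{t.LC}
Let $F$ be an orientation-preserving homeomorphism of the plane without fixed point. Suppose that $F$ commutes with a discrete group $D$ of orientation-preserving homeomorphisms acting freely and properly. Then there is a $D$-invariant oriented topological foliation such that every leaf is disjoint from its image under $F$, and every point $z$ is joined to $F(z)$ by a positively transverse path.
\end{thm}

Let $W$ be the complement in $\T^2$ of the projection of $\Fix(\tilde f)$. For each component of $W$, apply Theorem~\ref{t.LC} to $\tilde f$ on one component of its preimage, with $D$ the stabilizer of that component in $\Z^2$. We get an oriented foliation $\cF$ of $W$, without singularities. We use the same letter for its lifts.

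\begin{lem}\label{l.closedleaf}
If $\tilde f$ has no fixed point, then $\cF$ has a closed leaf.
\end{lem}

\begin{proof}
Otherwise $\cF$ is a foliation of $\T^2$ without closed leaf. By Kneser's theorem it is the suspension of a circle homeomorphism with irrational rotation number (see \cite[Chapter I]{HH}). Poincar\'e's semi-conjugacy then gives a continuous function $h\colon\R^2\to\R$, constant on the leaves and non-decreasing along positively transverse paths, such that
$$h(z+w)=h(z)+\lambda(w)\qquad(w\in\Z^2),$$
where $\lambda$ is a linear form which is injective on $\Z^2$.

We have $h\circ\tilde f-h\geq0$. Since $h-\lambda$ is $\Z^2$-periodic, the $\mu$-integral of $h\circ\tilde f-h$ is $\lambda(\rho_\mu(\tilde f))=0$. So there is $z\in\R^2$, projecting to a recurrent point of $f$, such that $h$ is constant on the full $\tilde f$-orbit of $z$. Then $h$ is constant on a positively transverse path from $\tilde f^{-1}(z)$ to $\tilde f(z)$ through $z$, hence on a neighbourhood $V$ of $z$. If $\tilde f^k(z)\in V+w$ with $w\in\Z^2$, then $\lambda(w)=0$, so $w=0$. Thus $z$ is recurrent for $\tilde f$, contradicting Lemma~\ref{l.wandering}.
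\end{proof}

Let $\gamma_0$ be a component of $\T^2\setminus W$ if there is one, and a closed leaf of $\cF$ otherwise. It is an essential simple closed curve. After a linear change of coordinates, its homology class is $(0,1)$.

\subsection{Barriers}

Let $\A=\R\times\R/\Z$, an intermediate cover between $\R^2$ and $\T^2$. For $g\in H'$, let $\hat g$ be the homeomorphism of $\A$ induced by $\tilde g$. Let $\hat\mu$ be the lift of $\mu$ to $\A$ and $\Sigma$ its support. If $\gamma\subset\A$ is an essential simple closed curve, $L(\gamma)$ denotes the component of $\A\setminus\gamma$ containing the left end.

\begin{lem}[No flux]\label{l.flux}
For every $g\in H'$ and every essential simple closed curve $\gamma\subset\A$,
$$\hat\mu\big(L(\hat g\gamma)\setminus L(\gamma)\big)=\hat\mu\big(L(\gamma)\setminus L(\hat g\gamma)\big).$$
\end{lem}

\begin{proof}
Let $L$ be a Borel set which differs from $\{x<0\}$ by a bounded set. Since $\hat g$ preserves $\hat\mu$, the number $\int(1_{\hat gL}-1_L)\,d\hat\mu$ does not depend on $L$. Taking $L=\{x<t\}$ and averaging over $t\in[0,1]$ shows that it is the first coordinate of $\rho_\mu(\tilde g)$, which is $0$.
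\end{proof}

\begin{dfn}[Barriers]
Let $a\in A\setminus\{\id\}$. An essential simple closed curve $\gamma\subset\A$ is a \emph{fixed barrier} for $a$ if $\hat a$ fixes it pointwise, and a \emph{free barrier} for $a$ if $\hat a\gamma\cap\gamma=\emptyset$.
\end{dfn}

The lifts of $\gamma_0$ to $\A$ are barriers for $f$, and so are all closed leaves of $\cF$ in $\A$. We will use three immediate facts.
\begin{enumerate}
\item[(B1)] If $\gamma$ is a barrier for $a$ and $g\in H'$, then $\hat g\gamma$ is a barrier of the same type for $gag^{-1}$.
\item[(B2)] Two fixed barriers are equal or disjoint, since they are lifts of curves of $\cC$.
\item[(B3)] If $\gamma$ is a barrier for $a$, then $L(\gamma)$ is $\hat a$-invariant up to a null set. If $\gamma$ is free, the closed annulus between $\gamma$ and $\hat a\gamma$ is disjoint from $\Sigma$.
\end{enumerate}
Indeed, when $\gamma$ is free the sets $L(\hat a^k\gamma)$ are nested. By Lemma~\ref{l.flux} they coincide up to null sets, so the open annulus between $\hat a^{-1}\gamma$ and $\hat a^2\gamma$ is null. This gives (B3).

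\paragraph{Rotation numbers --} For $z\in\A$ with lift $\tilde z$, let $r_a(z)$ be the limit, when it exists, of the second coordinate of $(\tilde a^k(\tilde z)-\tilde z)/k$ as $k\to+\infty$. It only depends on the projection of $z$ to $\T^2$, and it exists almost everywhere by Birkhoff's theorem.

\begin{lem}\label{l.irrational}
If $a\in A\setminus\{\id\}$ has a barrier, then $\hat\mu$-almost every $z\in\A$ is recurrent for $\hat a$, and $r_a(z)$ is irrational.
\end{lem}

\begin{proof}
The integer translates of a barrier are barriers. By (B3), $\A$ is exhausted by bounded sets which are $\hat a$-invariant up to null sets. Poincar\'e's theorem gives the recurrence.

Suppose $r_a=p/q$ on a set of positive measure, with $q\geq1$. Put $F=\tilde a^q-(0,p)$, a lift of $a^q\neq\id$. Apply the ergodic decomposition on one of the bounded invariant sets above. By $(\ast)$ we get an $\hat a^q$-ergodic probability measure $\nu$ on $\A$ which gives no mass to the projection of $\Fix(F)$, and for which the second coordinate $\phi$ of $F-\id$ has mean zero.

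Atkinson's theorem \cite{Atkinson} states that, in this situation, for every set $V$ with $\nu(V)>0$ and every $\varepsilon>0$, some point of $V$ returns to $V$ with Birkhoff sum of $\phi$ less than $\varepsilon$ in absolute value. So every point in the support of $\nu$ lifts to a non-wandering point of $F$. By Lemma~\ref{l.wandering}, $\nu$ is supported on the projection of $\Fix(F)$, a contradiction.
\end{proof}

The next lemma is a variant of Franks' generalization of the Poincar\'e--Birkhoff theorem \cite{Franks}.

\begin{lem}[Separation]\label{l.separation}
Let $z_+,z_-\in\A$ be recurrent points of $\hat f$ with $r_f(z_+)>0>r_f(z_-)$. Then some barrier for $f$ separates $z_+$ from $z_-$.
\end{lem}

\begin{proof}
Both points lie over $W$. If they belong to different components of the preimage of $W$, a fixed barrier separates them. Assume that they belong to the same component, which is an essential open annulus foliated by $\cF$. No positively transverse loop in this annulus has degree $0$, because it would lift to a loop in the plane. By concatenating multiples, we see that two positively transverse loops whose degrees have opposite signs are disjoint.

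Every point close to $\hat f^{-1}(z_+)$ is joined to $z_+$ by a positively transverse path, obtained by modifying a given one inside a flow box. Follow the orbit of $z_+$ by positively transverse paths until a late return close to $\hat f^{-1}(z_+)$, and close up. This gives a positively transverse loop $\beta_+$ through $z_+$, whose degree is positive because $r_f(z_+)>0$. In the same way we get a loop $\beta_-$ of negative degree through $z_-$.

The loop $\beta_\pm$ is locally injective, so it has a simple subloop $\beta_\pm^0$. This subloop meets $\beta_\pm$, hence has degree $\pm1$. The curves $\beta_+^0$ and $\beta_-^0$ are disjoint and bound a compact annulus. As their degrees are opposite, the leaves enter this annulus along both curves, or exit it along both. By the Poincar\'e--Bendixson theorem it contains an essential closed leaf $\gamma$. A positively transverse loop cannot meet a separating leaf, so $\gamma$ separates $\beta_+$ from $\beta_-$.
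\end{proof}

The proof of the following lemma is postponed to \S\ref{ss.key}.

\begin{lem}[Key Lemma]\label{l.key}
If $\gamma$ is a barrier for $f$ and $g\in H'$, then $L(\gamma)$ is $\hat g$-invariant up to a null set.
\end{lem}

\paragraph{End of the proof of Proposition~\ref{p.torus} --} There are only countably many sets of the form $L(\gamma)\cap\Sigma$ with $\gamma$ a barrier for $f$. Indeed $f$ has countably many fixed barriers, and a free barrier is disjoint from $\Sigma$, so a small perturbation of it does not change $L(\gamma)\cap\Sigma$.

Let $g\in H'$. By the Key Lemma, for almost every $z$, no barrier for $f$ separates $z$ from $\hat g(z)$. By Lemma~\ref{l.irrational}, for almost every $z$, both points are recurrent for $\hat f$ and have non-zero rotation number. By Lemma~\ref{l.separation}, $r_f(z)$ and $r_f(\hat g(z))$ have the same sign.

So the sets $E_\pm=\{\pm r_f>0\}\subset\T^2$ are $H'$-invariant up to null sets. Applying \eqref{e.zero} to the restriction of $\mu$ to $E_\pm$, and using Birkhoff's theorem, we obtain
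$$\int_{E_+}r_f\,d\mu=\int_{E_-}r_f\,d\mu=0.$$
Hence $r_f=0$ almost everywhere. This contradicts Lemma~\ref{l.irrational}.\qed

\subsection{Proof of the Key Lemma}\label{ss.key}

\begin{lem}[No crossing]\label{l.crossing}
Suppose $a\in A\setminus\{\id\}$ has a barrier. Let $\gamma_1$ be an essential simple closed curve of $\A$ disjoint from $\Sigma$, and let $\gamma_2=\hat g\gamma_1$ with $g\in H'$. Assume that $\hat a\gamma_i$ is isotopic to $\gamma_i$ in $\A\setminus\Sigma$ for $i=1,2$. Then $\gamma_1$ and $\gamma_2$ are isotopic in $\A\setminus\Sigma$.
\end{lem}

\begin{proof}
Move the two curves by isotopies in $\A\setminus\Sigma$ so that they are transverse and have the least possible number of intersection points. The sets $L(\gamma_i)\cap\Sigma$ do not change. So, by Lemma~\ref{l.flux}, the sets $L(\gamma_1)\setminus L(\gamma_2)$ and $L(\gamma_2)\setminus L(\gamma_1)$ still have the same measure. If the curves are now disjoint, the annulus between them is null. It is therefore disjoint from $\Sigma$, and we are done.

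Suppose that they intersect. The pairs $(\gamma_1,\gamma_2)$ and $(\hat a\gamma_1,\hat a\gamma_2)$ are both in minimal position in $\A\setminus\Sigma$, and they are isotopic term by term. Then a single compactly supported isotopy of $\A\setminus\Sigma$ carries the second pair to the first. This is \cite[Lemma 2.9]{FM}, applied in a compact subsurface which contains the two isotopies. Composing $\hat a$ with the end of this isotopy gives a homeomorphism $\Phi$ of $\A$ which preserves $\gamma_1$ and $\gamma_2$, and which has a lift $\widetilde\Phi$ equal to $\tilde a$ on the preimage of $\Sigma$.

The curves $\gamma_1$ and $\gamma_2$ are isotopic in $\A$. By the bigon criterion \cite[Proposition 1.7]{FM}, some component $D$ of $\A\setminus(\gamma_1\cup\gamma_2)$ is a bigon. By minimality $D$ meets $\Sigma$, so $\hat\mu(D)>0$. The map $\Phi$ permutes the finitely many components of $\A\setminus(\gamma_1\cup\gamma_2)$. Hence, if $\widetilde D$ is a lift of $D$, there are integers $q\geq1$ and $p$ with
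$$\widetilde\Phi^q(\widetilde D)=\widetilde D+(0,p).$$
Since $\widetilde D$ is bounded, $r_a=p/q$ on $D\cap\Sigma$. This contradicts Lemma~\ref{l.irrational}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.key}]
Put $f_1=gfg^{-1}\in A$ and $\delta=\hat g\gamma$. By (B1), $\delta$ is a barrier for $f_1$. If $\gamma$ is fixed, then $L(\gamma)$ and $L(\delta)$ are nested by (B2), and Lemma~\ref{l.flux} concludes.

Suppose $\gamma$ is free. Since $f$ commutes with $f_1$, both $\delta$ and $\hat f\delta$ are free barriers for $f_1$. By (B3) they are disjoint from $\Sigma$, and their isotopy classes in $\A\setminus\Sigma$ are preserved by $\hat f_1$. Lemma~\ref{l.crossing} with $a=f_1$ shows that they are isotopic. In other words, $\hat f$ preserves the isotopy class of $\delta$.

By (B3), $\hat f$ also preserves the isotopy class of $\gamma$. Lemma~\ref{l.crossing} with $a=f$ now shows that $\gamma$ and $\delta$ are isotopic in $\A\setminus\Sigma$. Therefore $L(\gamma)\cap\Sigma=L(\delta)\cap\Sigma$.
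\end{proof}

\section{The case of an invariant circle}\label{s.circle}

\begin{prop}\label{p.circle}
Let $G\subset\Diff^\omega(S)$ be a solvable group without finite orbit. Suppose that $G$ preserves an embedded analytic circle $C$ and an orientation of $C$. Then $\ell(G)\leq4$.
\end{prop}

\subsection{Reduction to formal vector fields}

The group $G$ preserves a probability measure on $C$, whose support is infinite. So the rotation number is a homomorphism on $G$, and the elements of its kernel fix that support pointwise. By analyticity, $G'$ fixes $C$ pointwise.

Take analytic coordinates $(x,y)\in\R/\Z\times(-1,1)$ with $C=\{y=0\}$. An element $f$ fixing $C$ pointwise has the form $(x+O(y),\,c_f(x)y+O(y^2))$, and $f\mapsto c_f$ is a homomorphism to an abelian group. Hence the elements of $U=G''$ have the form
\begin{equation}\label{e.unipotent}
f(x,y)=\big(x+O(y),\,y+O(y^2)\big).
\end{equation}
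We must prove that $U$ is metabelian. As in \cite{ET,MR}, we distinguish cases according to the rank of an abelian algebra of vector fields and to its first integrals. The argument is global along $C$ only in Lemma~\ref{l.tangent}.

\paragraph{Formal functions and vector fields --} Let $\cM$ be the field of real meromorphic functions on $C$. Put
$$R=C^\omega(C)[[y]],\qquad K=\cM((y)),\qquad \cD=K\partial_x\oplus K\partial_y.$$
By Taylor expansion, each $g\in G$ defines an automorphism $g^*u=u\circ g$ of the field $K$. It preserves $R$ and the order in $y$, and it determines $g$. The group $G$ acts on $\cD$ by $g\cdot X=(g^*)^{-1}Xg^*$. A non-zero $X\in\cD$ can be written
\begin{equation}\label{e.leading}
X=y^m\big((\alpha(x)+O(y))\,\partial_x+(\beta(x)+O(y))\,y\partial_y\big),\qquad(\alpha,\beta)\not\equiv(0,0).
\end{equation}
The integer $m$ is the \emph{order} of $X$. It is preserved by $G$.

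\paragraph{Logarithms --} Let $f\in U$. By \eqref{e.unipotent}, $f^*-1$ raises the order of every element of $K$. So the series $\log f^*$ converges $y$-adically, to a vector field
$$\log f\in yR\,\partial_x+y^2R\,\partial_y$$
with $f^*=\exp(\log f)$. The following properties are formal consequences of the definition.
\begin{itemize}
\item Two elements of $U$ commute if and only if their logarithms do, and $g\cdot\log f=\log(gfg^{-1})$.
\item If $f^*u=u$, then $(\log f)(u)=0$. If $f\cdot X=X$, then $[\log f,X]=0$.
\item The vector field $f\cdot X-X$ is zero or has greater order than $X$.
\end{itemize}

We may assume that $U$ is not trivial. Let $B$ be the last non-trivial term of its derived series, and let $\fb$ be the real vector space spanned by $\log B$. It is a non-zero $G$-invariant space of commuting vector fields.

\subsection{Rank two}

\begin{lem}\label{l.ranktwo}
If $\fb$ contains two vector fields $X,Y$ which are independent over $K$, then $U$ is metabelian.
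\end{lem}

\begin{proof}
If $uX+vY$ commutes with $X$ and $Y$, then $X$ and $Y$ annihilate $u$ and $v$, so $u,v\in\R$. Hence $\fb=\R X\oplus\R Y$, and $\fb$ is its own centralizer in $\cD$. The elements of the kernel of $U\to\GL(\fb)$ therefore have their logarithms in $\fb$, so this kernel is abelian. The image consists of unipotent maps, because $Z\mapsto f\cdot Z-Z$ raises the order and $\fb$ has finite dimension. A group of unipotent $2\times2$ matrices is abelian.
\end{proof}

\subsection{Rank one}

Assume now that $\fb\subset KX$, where $X$ is the logarithm of a non-trivial element of $B$. Write $X$ as in \eqref{e.leading}; the functions $\alpha$ and $\beta$ are analytic. Let
$$k=\{u\in K;\ X(u)=0\}$$
be its field of first integrals. For $g\in G$, the vector field $g\cdot X$ commutes with $X$ and has the same order. So
$$g\cdot X=u_gX,\qquad\text{with $u_g\in k$ of order $0$.}$$
In particular $G$ preserves $k$. For $f\in U$ we have $u_f=1+O(y)$. We will use two remarks.
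\begin{enumerate}
\item[(R1)] If $f\in U$ fixes a non-constant $u\in k$, then $\log f\in KX$. Indeed $\log f$ and $X$ both lie in the kernel of $du$.
\item[(R2)] The elements $f\in U$ with $\log f\in KX$ and $u_f=1$ commute with one another. Indeed their logarithms commute with $X$, hence lie in the abelian algebra $kX$.
\end{enumerate}

\begin{lem}[Transverse case]\label{l.transverse}
If $\alpha\equiv0$, then $U$ is metabelian.
\end{lem}

\begin{proof}
Here $X$ is a multiple of $\partial_y+c\,\partial_x$, with $c\in\cM[[y]]$. Solving $\partial_yu=-c\,\partial_xu$ term by term shows that $k\subset\cM[[y]]$ and that $u\mapsto u|_{y=0}$ is a bijection from $k$ to $\cM$. Since $U$ does not change $u|_{y=0}$, it fixes $k$ pointwise. So $f\mapsto u_f$ is a homomorphism from $U$ to the multiplicative group of $k$. Its kernel is abelian by (R1) and (R2).
\end{proof}

\begin{lem}[Tangent case]\label{l.tangent}
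If $\alpha\not\equiv0$, then $U$ is metabelian.
\end{lem}

\begin{proof}
If $u=u_0(x)+O(y)$ belongs to $k$, then $\alpha u_0'=0$, so $u_0$ is constant. Applied to $u_g$, this shows that $g\cdot X$ and $X$ have the same leading term up to a non-zero constant. So the zeros of $\alpha$ form a finite $G$-invariant subset of $C$. As $G$ has no finite orbit, \emph{$\alpha$ does not vanish}.

Thus $X=X(x)(\partial_x+c\,y\partial_y)$, where $X(x)$ is $y^m$ times a unit of $R$, and $c=\sum c_jy^j\in R$. The coefficients of a first integral $u=\sum u_jy^j$ satisfy
$$u_j'+jc_0u_j=-\sum_{i<j}i\,c_{j-i}\,u_i.$$
These linear differential equations have no singular point. By induction all the $u_j$ are analytic, and the first non-zero one vanishes nowhere.

\emph{Case 1. $k=\R$.} Then $u_f=1$ for all $f\in U$, so $\log U$ lies in the centralizer of $X$ in $\cD$. This centralizer is $kX$, or else it is $kX\oplus kY$ for any of its elements $Y\notin KX$. In both cases it is abelian, and so is $U$.

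\emph{Case 2. $k\neq\R$.} After subtracting a constant or inverting, we find $u\in k$ of order $j>0$. Its leading coefficient has constant sign, so $\pm u$ has a $j$-th root $s\in k$, equal to $y$ times a unit of $R$. Then
$$R=C^\omega(C)[[s]],\qquad k=\R((s)),$$
and $X=X(x)\,\partial_x$ in the coordinates $(x,s)$.

The group $U$ acts on $k$ by substitutions $s\mapsto s+O(s^2)$. A solvable group of such substitutions is abelian, by Item 2 of Theorem~\ref{t.MR} with $n=1$. So every $f\in U'$ fixes $k$ pointwise. By (R1), $\log f=aX$, where $a=(\log f)(x)/X(x)$ has analytic coefficients. Moreover $f$ acts on $kX$ as multiplication by $u_f$. Taking the logarithm of this action gives $-[aX,X]=(\log u_f)X$, that is,
$$\partial_xa=\frac{\log u_f}{X(x)},\qquad\text{where }\log u_f\in s\,\R[[s]].$$
Every coefficient of the left-hand side has mean zero on $C$. If $u_f\neq1$, the leading coefficient of the right-hand side vanishes nowhere, which is impossible. So $u_f=1$ for every $f\in U'$, and $U'$ is abelian by (R2).
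\end{proof}

Proposition~\ref{p.circle} follows from Lemmas~\ref{l.ranktwo}, \ref{l.transverse} and~\ref{l.tangent}.

\section{Proof of Theorem \ref{t.length}}\label{s.proof}

\subsection{The upper bound}

By \S\ref{ss.reducible} we may assume that $S$ is oriented and that $G$ preserves the orientation. We go through the three cases of Theorem~\ref{t.structure}.

If $G$ has a finite orbit, Corollary~\ref{c.finite} applies. If $G$ has no finite orbit and preserves a finite union of circles, a subgroup of finite index preserves one of them with its orientation, and Proposition~\ref{p.circle} applies.

In the last case, $G$ is an extension of a solvable subgroup of $\GL(2,\Z)$ by a metabelian normal subgroup. Since $\GL(2,\Z)$ is virtually free, its solvable subgroups are virtually cyclic. Hence $\ell_v(G)\leq3$.

\subsection{Groups of virtual derived length four}\label{ss.examples}

\paragraph{The projective plane --} On the unit sphere of $\R^3$, let $w=x_1^2+x_2^2$, let $P$ be the gradient of $w$, and let $Q=x_1\partial_{x_2}-x_2\partial_{x_1}$. The four vector fields
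$$\frac{\sin^2\pi w}{4\pi w(1-w)}\,P,\qquad-\frac{\sin\pi w\cos\pi w}{4\pi w(1-w)}\,P,\qquad x_1^2\,Q,\qquad x_1x_2\,Q$$
are analytic and invariant under the antipodal map. Let $G$ be the group of analytic diffeomorphisms of the projective plane generated by their flows. It is generated by divisible subgroups, so it has no proper subgroup of finite index, and $\ell_v(G)=\ell(G)$.

The open set $\{x_1>0,\ x_3>0\}$ is invariant. It has global coordinates
$$(\sigma,\tau)=(-\cot\pi w,\ x_2/x_1)\in\R^2.$$
Since $P(w)=4w(1-w)$ and $Q(\tau)=w/x_1^2$, the four vector fields become
$$\partial_\sigma,\qquad\sigma\partial_\sigma,\qquad w\,\partial_\tau,\qquad w\,\tau\partial_\tau,$$
where $w$ is a bounded and strictly increasing function of $\sigma$. So $G$ embeds in the group of maps
$$(\sigma,\tau)\mapsto\big(a\sigma+b,\ e^{u(\sigma)}\tau+v(\sigma)\big),$$
and $\ell(G)\leq4$.

Let $T(\sigma,\tau)=(\sigma+1,\tau)$, $D_u(\sigma,\tau)=(\sigma,e^{u(\sigma)}\tau)$ and $V_u(\sigma,\tau)=(\sigma,\tau+u(\sigma))$. Put $\Delta u(\sigma)=u(\sigma-1)-u(\sigma)$. Then
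$$[T,D_u]=D_{\Delta u},\qquad[T,V_u]=V_{\Delta u}.$$
We have $T\in G'$ and $D_w,V_w\in G$, so $G''$ contains $D_{\Delta^2w}$ and $V_{\Delta^2w}$. The function $w$ is not affine on $\Z$, so $\Delta^2w\not\equiv0$, and these two maps do not commute. Hence $\ell(G)=4$.

\paragraph{The other surfaces --} The group $G$ fixes the point $[0:0:1]$ and preserves the line $\{x_1=0\}$ through it. So it acts faithfully and analytically on the blow-up at this point. There it again has a fixed point with an invariant tangent direction: the point given by that line, with the direction of the exceptional circle. Repeating, we obtain a faithful action of $G$ on every closed non-orientable surface. Lifting to orientation covers gives one on every closed orientable surface. Since the analytic structure of a closed surface is unique up to isomorphism \cite{Grauert}, the proof of Theorem~\ref{t.length} is complete.\qed

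\subsection{Proof of Corollary \ref{c.three}}

After passing to a subgroup of finite index, $G$ preserves a component $S$ of $\partial M$, and by Theorem~\ref{t.length} its image in $\Diff^\omega(S)$ has derived length at most $4$. Let $N$ be the kernel of the action on $S$, and let $p\in S$. The derivatives at $p$ of the elements of $N'$ are the identity on $T_pS$ and on $T_pM/T_pS$, so they are unipotent. Theorem~\ref{t.MR} gives $\ell(N')\leq5$. Hence $\ell(G)\leq4+1+5$.\qed

\section{Conclusion}\label{s.conclusion}

Two questions are not settled here.

\paragraph{The finite index --} Our proof does not bound the index of the subgroup in Theorem~\ref{t.length}, because it does not control how $G$ permutes the points or circles of Theorem~\ref{t.structure}. We do not know whether $\ell(G)$ itself is bounded for a fixed surface. For comparison, the optimal bound for solvable subgroups of the complex plane Cremona group is $5$ \cite{FuHe}.

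\paragraph{Higher dimensions --} We leave the Problem open for closed manifolds of dimension at least three. On a surface, a proper invariant analytic set has dimension at most one, and the action on it is easy to describe. In higher dimension it may be a manifold of any smaller dimension with zero Euler characteristic, and our treatment of zero Euler characteristic relies on Brouwer's theory of the plane.

\end{document}
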